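\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}\newtheorem{defin}{Definition}
\theoremstyle{remark}\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand\bR{{\mathbb R}}\newcommand\bT{{\mathbb T}}\newcommand\bZ{{\mathbb Z}}
\newcommand\cO{{\mathcal O}}\newcommand\cC{{\mathcal C}}
\newcommand\cA{{\mathcal A}}\newcommand\cB{{\mathcal B}}
\newcommand\ve{\varepsilon}\newcommand\by{{\mathbf y}}
\title{On slow mixing in dispersing billiards with edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every dimension $d\ge3$, a dispersing billiard with finite horizon that is not exponentially mixing. The scatterers are $C^\infty$, have positive curvature, and overlap only in pairs and transversally. For generic smooth observables, the correlations of the map and of the flow are not $O(\exp(-n^{\beta}))$ for any $\beta>1/2$. The cause is the complexity of the singularities. In the plane, the billiard map of every such table is known to mix exponentially.
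\end{abstract}

\maketitle

\section{Introduction}

Dispersing billiards are among the basic mechanical models of chaos. Their statistical theory rests on the principle that hyperbolicity stretches small sets faster than singularities cut them. We show that from dimension three on this principle can fail badly enough to destroy exponential mixing.

In the plane the principle holds. For disjoint scatterers and finite horizon, exponential mixing was proved by Young \cite{You} for the map and by Baladi, Demers and Liverani \cite{BDL} for the flow. Chernov \cite{Che} treated the map for tables with corners under a hypothesis on the complexity of the singularities, and De~Simoi and T\'oth \cite{DT} removed that hypothesis. Thus every planar dispersing billiard map with finite horizon and no cusps mixes exponentially. The known slowly mixing examples owe their behaviour to a loss of hyperbolicity, at cusps \cite{CM} or at flat points \cite{CZ}.

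In higher dimensions complexity has been the main obstacle; see the survey \cite{Sz}. B\'alint and T\'oth proved exponential mixing for disjoint scatterers under a complexity hypothesis \cite{BT08}, and later found a table that violates it \cite{BT12}. That example concerns the hypothesis and does not exhibit slow mixing. Eslami \cite{Esl} studied piecewise expanding maps with very general discontinuities, with the complexity problem for billiards as a stated motivation. Very recently Canestrari, Chen and Liverani \cite{CCL} proved exponential mixing for disjoint spheres with finite horizon in dimension three, with no complexity hypothesis. They expect their method to extend to all smooth disjoint scatterers, and remark that for tables with edges some complexity estimate seems unavoidable.

Tables with edges arise as soon as scatterers overlap, and one may hope that, as in \cite{DT}, the estimate they require is always true. We prove that exponential mixing itself can fail. Any table of dimension $d\ge3$ can be made slowly mixing by adding finitely many smooth strictly convex scatterers inside an arbitrarily small ball. To our knowledge these are the first dispersing billiards with finite horizon, without cusps or flat points, that are not exponentially mixing.

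The closest earlier results are the piecewise expanding $C^r$ maps of Tsujii \cite{Tsu} and Buzzi \cite{Buz}, for which complexity ruins the theory of absolutely continuous invariant measures. We borrow from them the general idea of arranging persistent cutting at a sequence of ever smaller scales. However, a billiard map is invertible and preserves a smooth measure, so small sets cannot be absorbed. Moreover, one can prescribe only the mirrors and not the map. A different mechanism is needed.

Our mechanism is that of a Fresnel reflector. A narrow beam leaves a convex mirror and circulates in a loop where the expansion is weak. In each round it is halved by several edges, and the halves are brought back into the loop by other edges. After about $n$ collisions each of the exponentially many pieces lands on its own facet of a single convex mirror. The facet is placed so as to send the piece straight back, and by reversibility a proportion of the beam \emph{independent of $n$} returns to where it started. The escape rate from this trap is therefore $O(1/n)$. Different pieces meet the edges at different places, which allows us to adjust the edges for each piece separately by a $C^\infty$-small perturbation. Besides this idea we use standard hyperbolic estimates and a one-parameter variant of the classical two-mirror periscope (compare \cite{PTT}).

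Let us also say what is not proved. Our tables are very special, and we make no claim about generic or analytic tables, or about tables without edges. We give no upper bound on correlations and do not address ergodicity, for which the theory of \cite{BCST02} assumes algebraic boundaries. We do show that the slow decay cannot be explained by a decomposition into finitely many exponentially mixing parts.

The paper is organized as follows. Section~\ref{sec:setting} describes the setting and Section~\ref{sec:results} states the results. Section~\ref{sec:hyp} contains two lemmas on hyperbolic sequences. In Section~\ref{sec:mirrors} we build the unperturbed mirrors, and in Section~\ref{sec:sites} we describe the allowed perturbations. The traps are constructed in Section~\ref{sec:traps}. In Section~\ref{sec:corr} we deduce the lower bounds on correlations.

\section{Setting}\label{sec:setting}

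Throughout, $d\ge3$, $m=d-1$, and $\bT^d$ is a flat torus.

\begin{defin}
A \emph{body} is a compact convex set with non-empty interior whose boundary is $C^\infty$ and has positive definite second fundamental form. A finite family of bodies, in $\bR^d$ or embedded in $\bT^d$, is \emph{simple} if each body meets at most one other and their boundaries intersect transversally. Such an intersection is an \emph{edge}. A \emph{table} $Q$ is the complement in $\bT^d$ of the interiors of a simple family. It has \emph{finite horizon} if the straight segments contained in $Q$ have bounded length.
\end{defin}

Transversality excludes cusps. A table is connected, since the union of two overlapping bodies is star-shaped about an interior point.

Let $M$ be the space of outgoing unit vectors based on $\partial Q$, and $T:M\to M$ the billiard map. It preserves the probability measure $\mu$ proportional to $\cos\varphi\,dq\,dv$, where $\varphi$ is the angle with the normal. The billiard flow $\Phi^t$ preserves the normalized volume $\nu$ on $Q\times S^{d-1}$. For $f$ in the Fr\'echet space $C^\infty=C^\infty(\bT^d\times S^{d-1},\bR)$ set
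\[
\cC_n(f)=\int f\cdot f\circ T^n\,d\mu-\Big(\int f\,d\mu\Big)^2,\qquad
\hat\cC_t(f)=\int f\cdot f\circ\Phi^t\,d\nu-\Big(\int f\,d\nu\Big)^2 .
\]

\section{Statement of the main results}\label{sec:results}

\begin{thm}\label{main}
Let $d\ge3$ and let $\omega(t)\to\infty$ as $t\to\infty$, arbitrarily slowly. There is a simple family $\cO$ in the open unit ball of $\bR^d$ with the following property. Take any table and any ball embedded in its interior, and let $Q$ be obtained by adding a rescaled copy of $\cO$ in that ball. Then, for all $f$ in a residual subset of $C^\infty$,
\[
\limsup_{n\to\infty}e^{\omega(n)\sqrt n}\,|\cC_n(f)|=\infty
\quad\text{and}\quad
\limsup_{t\to\infty}e^{\omega(t)\sqrt t}\,|\hat\cC_t(f)|=\infty .
\]
\end{thm}

In every dimension there are tables with finite horizon formed by disjoint balls \cite{HZ,BoT}. Explicit ones are given in \cite{Esl26,NT} for $d=3$ and in \cite{NT} for $d=4$. Adding scatterers preserves finite horizon, so we obtain the following.

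\begin{cor}
In every dimension $d\ge3$ there is a table with finite horizon for which neither the billiard map nor the billiard flow is exponentially mixing on $C^\infty$ observables.
\end{cor}

Theorem~\ref{main} is deduced from the next result, which concerns only trajectories that bounce among the bodies of $\cO$.

\begin{thm}[Traps]\label{traps}
There are a simple family $\cO$ in $\bR^d$, an outward normal vector $\by_*$ of one of its isolated bodies, constants $c_0\in(0,1)$ and $c,C>0$, and integers $(n_k)_{k\ge k_0}$, which can be taken larger than any prescribed sequence, such that the following holds. Let
\[
\delta_k=e^{-kn_k},\qquad p_k=2n_k+2,
\]
and let $\cB_k\subset M$ be the ball of radius $C\delta_k$ about $\by_*$. For every $k\ge k_0$ and $J\ge1$ there is a set $\cA_{k,J}\subset\cB_k$ with
\[
\mu(\cA_{k,J})\ge c_0^J\,\mu(\cB_k)
\]
whose points return to $\cB_k$ after $p_k,2p_k,\dots,Jp_k$ collisions with $\cO$.

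Each of these $J$ excursions has length within $e^{-cn_k}$ of a number $t_k\in[cn_k,Cn_k]$. Each has a collision, whose index depends only on $k$, within distance $\sqrt{\delta_k}$ of an edge.
\end{thm}

The usual tools of the theory fail along with exponential mixing.

\begin{cor}\label{tools}
The tables $Q$ of Theorem~\ref{main} have the following properties.
\begin{enumerate}[label=(\alph*)]
\item No iterate of $T$ has finitely many ergodic components, each exponentially mixing on $C^\infty$ observables. In particular $(T,\mu)$ is not modelled by a Young tower with exponential tails.
\item The probability that $n$ consecutive collisions all take place on $\cO$ is $e^{-o(n)}$. Hence, if $Q$ has other scatterers, the frequency of collisions with $\cO$ satisfies no exponential large deviation bound.
\item The growth lemma fails. More precisely, there are no $C,q>0$ such that
\[
\mu\{\by\in\cB: T^n\by\text{ is based within }\ve\text{ of an edge}\}\le C\ve^q\mu(\cB)
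\]
for all $\ve>0$, all balls $\cB$ of small radius $\delta$ about $\by_*$, and all $n\ge C|\log\delta|$.
\end{enumerate}
\end{cor}

\section{Hyperbolic sequences}\label{sec:hyp}

The two lemmas of this section are standard. We include the proofs because we need the exact exponential rates. Let $\Lambda>1$ and $\ve_*=(1-\Lambda^{-1})/4$. For $\zeta=(u,s)\in\bR^m\times\bR^m$ write $|\zeta|=\max\{|u|,|s|\}$ and
\[
A(u,s)=(\Lambda u,\Lambda^{-1}s),\qquad H(u,s)=(2\Lambda u+s,-u).
\]
Below, each $B_i$ is either $A$ or $H$. If $\zeta_{i+1}=B_i\zeta_i+g_i$, then solving for $u_i$ and $s_{i+1}$ gives
\begin{equation}\label{cross}
\max\{|u_i|,|s_{i+1}|\}\le\Lambda^{-1}\max\{|u_{i+1}|,|s_i|\}+2|g_i| .
\end{equation}

\begin{lem}[Cones]\label{cones}
Suppose $|\zeta_{i+1}-B_i\zeta_i|\le\ve_i|\zeta_i|$ for $0\le i<l$, where $\ve_i\le\ve_*$. Let $\Gamma=\exp(2\Lambda\sum\ve_i)$.
\begin{enumerate}[label=(\alph*)]
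\item If $|s_0|\le|u_0|$, then $|s_i|\le|u_i|$ for all $i$, the sequence $|u_i|$ is non-decreasing, and $|u_i|\ge\Gamma^{-1}\Lambda^i|u_0|$.
\item In all cases, $|\zeta_i|\le\Gamma\max\{\Lambda^{-i}|\zeta_0|,\Lambda^{i-l}|\zeta_l|\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa_i=\Lambda^{-1}+2\ve_i$. Since $\kappa_i<1$, \eqref{cross} yields
\[
\max\{|u_i|,|s_{i+1}|\}\le\kappa_i\max\{|u_{i+1}|,|s_i|\}.
\]
If $|s_i|\le|u_i|$, the maximum on the right must be $|u_{i+1}|$. So the cone $|s|\le|u|$ is preserved forwards, with expansion at least $\kappa_i^{-1}$. Likewise the cone $|u|\le|s|$ is preserved backwards, with the same expansion. Every $\zeta_i$ lies in one of these cones, and both claims follow.
\end{proof}

\begin{lem}[Shadowing]\label{shadow}
Let $g_i$, $0\le i<l$, be $\ve_*$-Lipschitz maps on the ball $|\zeta|\le R$, with $|g_i(0)|\le\ve_*R/2$. Whenever $|s|,|u|\le R/4$, the equations $\zeta_{i+1}=B_i\zeta_i+g_i(\zeta_i)$ have a solution in this ball with $s_0=s$ and $u_l=u$.
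\end{lem}

\begin{proof}
If the $g_i$ are constant vectors, \eqref{cross} shows that any solution satisfies
\[
\max_i|\zeta_i|\le\max\{|s|,|u|\}+(2\ve_*)^{-1}\max_i|g_i| .
\]
This square linear system is therefore uniquely solvable. Send a sequence $(\zeta_i)$ in the ball to the solution with constant terms $g_i(\zeta_i)$. By the same estimate, this map preserves the ball and contracts by $1/2$.
\end{proof}

\section{The mirrors}\label{sec:mirrors}

A \emph{ray} is an oriented line. A \emph{mirror} is a germ of the boundary of a body. We first draw the central rays of the construction and then fit mirrors to them.

\subsection{The graph}
Fix a plane $\Pi\subset\bR^d$ and in it the lattice $5^{-1/2}\bZ^2$. We omit the factor $5^{-1/2}$ from coordinates. A knight's move is a segment of length one with no lattice point in its interior. Consider the directed graph
\[
(2,1)\to(0,0)\to
\left\{\begin{array}{ll}(1,2)\to(0,4)&\text{(branch 0)}\\ (2,-1)\to(1,1)&\text{(branch 1)}\end{array}\right\}
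\to(2,3)\to(0,2).
\]
We call it a \emph{module}, with \emph{splitter} $(0,0)$ and \emph{merger} $(2,3)$. The \emph{exit} is the graph consisting of $(2,1)\to(0,0)$, the branch $0$ given by $(0,0)\to(1,2)$, and the branch $1$ given by $(0,0)\to(2,-1)$. Its vertex $(0,0)$ is also called a splitter, and its vertex $(2,-1)$ is denoted by $E$.

Place $m$ translates of the module and one of the exit far apart. Join them cyclically, in this order, by directed paths of knight's moves, leaving $E$ as a dead end. Choose the paths so that no vertex is used twice and no two consecutive moves are equal. Segments may cross, but none passes through a vertex.

Let $P_0$ be the initial vertex of the first module, and call the segment leaving it the \emph{first segment}. A circuit from $P_0$ to $P_0$ is a \emph{round}. All rounds have the same length $L$, which is even because the knight's graph is bipartite. The \emph{level} of a vertex is its directed distance from $P_0$ modulo $L$, and a segment has the level of its initial vertex. Set
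\begin{equation}\label{lambda}
\lambda=1+2^{-m},\qquad\Lambda=\lambda^{1/L},\qquad\text{so that }\lambda^2<2 .
\end{equation}

Splitters and mergers are called \emph{junctions}. The segment at a junction that is common to both branches is its \emph{stem}. A directed path from a junction to the next one is a \emph{link}. Every link has at least two inner vertices, and at each of these we put a mirror reflecting the incoming segment into the outgoing one.

At a junction, let $d_*,d_0,d_1$ be the unit vectors pointing away from it along the stem and the two branches. We put two mirrors there, the \emph{faces} $0$ and $1$, where face $a$ has outward normal along $d_*+d_a$. Since $d_*\cdot d_a>0$ and $d_0\cdot d_1=0$,
\begin{equation}\label{acute}
\text{both normals have positive inner product with }d_*,\ d_0\text{ and }d_1 .
\end{equation}
The faces meet transversally along an edge whose tangent space is $\Pi^\perp$. Orient a ray near the stem towards the junction, let $\tau_a$ be the time at which it meets face $a$, and set
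\[
\Delta=\tau_0-\tau_1 .
\]
Thus face $a$ is met first exactly when $(2a-1)\Delta>0$.

\subsection{Curvatures}
Let $e_1,\dots,e_{m-1}$ be an orthonormal basis of $\Pi^\perp$. Here we use $d\ge3$. On a segment of level $i$, let $e_m$ be $(-1)^i$ times its direction rotated by $\pi/2$ in $\Pi$. These frames are carried into one another by the reflections.

Describe a ray near a segment of level $i$ by the points $q_i,q_{i+1}\in\bR^m$ where it crosses the hyperplanes orthogonal to the segment at its two ends. To first order, a reflection at a vertex of level $i$ preserves $q_i$ and adds $\Theta_iq_i$ to the slope:
\begin{equation}\label{jacobi}
q_{i+1}-2q_i+q_{i-1}=\Theta_iq_i,\qquad\Theta_i=2\cos\varphi\;V^*\mathcal KV .
\end{equation}
Here $\mathcal K$ is the second fundamental form of the mirror and $V$ is the projection along the ray onto its tangent space (see \cite[Section~2]{BCST03}). Every symmetric positive definite $\Theta_i$ is obtained from some $\mathcal K>0$.

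\begin{lem}\label{linear}
For small $\ve>0$ one can choose the second fundamental forms, and for each segment a linear change of coordinates $(q_i,q_{i+1})\mapsto z=(u,s)$, so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $(q_i,q_{i+1})=(\Lambda^{-1}u+s,\;u+\Lambda^{-1}s)+O(\ve|z|)$.
\item Each reflection from a segment to a following one has derivative $A$ at $z=0$.
\item If $u=0$, then $(q_i,q_{i+1})=(Z_is,\Lambda^{-1}Z_{i+1}s)$. The matrices $Z_i$ are invertible, and $Z_i=I$ at the levels of the junctions and of $E$.
\item The covectors $\ell_j=\partial_u\Delta(0)$ at the splitters of the modules $j=1,\dots,m$ are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Let $1=i_1<\dots<i_m<L$ be the levels of these splitters, and let $i_{m+1}=i_1+L$. Define an $L$-periodic sequence by
\[
Z_{i_j+1}^{-1}=I+\ve(e_je_m^{\mathsf T}+e_me_j^{\mathsf T})\quad(1\le j<m),
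\]
and $Z_i=I$ at all other levels. Put $S_i=\Lambda^{-i}Z_i$ and $\Theta_i=(S_{i+1}+S_{i-1})S_i^{-1}-2I$. Of any two consecutive $Z_i$ one is $I$, so $\Theta_i$ is symmetric. It is close to $(\Lambda+\Lambda^{-1}-2)I$ and hence positive. We use it for all the mirrors of level $i$ introduced so far. Then $S_i$ solves \eqref{jacobi}, and so does
\[
U_i=S_iG_i,\qquad G_i=(\Lambda-\Lambda^{-1})\sum_{l<i}(S_lS_{l+1})^{-1},
\]
because $S_{i+1}(G_{i+1}-G_i)=S_{i-1}(G_i-G_{i-1})$. The matrices $G_i$ are symmetric, $G_{i+L}=\lambda^2G_i$, and $U_i=\Lambda^i(I+O(\ve))$. On a segment of level $i$ define $(u,s)$ by
\[
q_l=\Lambda^{-i-1}U_lu+\Lambda^iS_ls,\qquad l=i,i+1 .
\]
This depends only on $i$ modulo $L$ and gives (a), (b) and (c).

At a splitter of level $i$, the function $\Delta$ vanishes on rays through the vertex, and the two normals are distinct and lie in $\Pi$. So the differential of $\Delta$ is a non-zero multiple of $e_m\cdot q_i$, and $\ell_j$ is a non-zero multiple of $u\mapsto G_{i_j}e_m\cdot u$. For $j<m$, the vector $(G_{i_{j+1}}-G_{i_j})e_m$ is a combination of $e_j$ and $e_m$ with positive coefficients. For $j=m$ it is a positive multiple of $e_m$. Since $G_{i_{m+1}}=\lambda^2G_{i_1}$, the vectors $G_{i_1}e_m,\dots,G_{i_m}e_m$ span $\bR^m$.
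\end{proof}

If a ray has coordinates $(u,s)$, we give the reversed ray the coordinates $(s,u)$. Reflections along the reversed graph then also have derivative $A$.

At $E$ we put a mirror perpendicular to the incoming segment, with $\mathcal K=(\Lambda-1)I$. By \eqref{jacobi}, to first order it preserves $q_{i+1}$ and replaces $q_i$ by $2\Lambda q_{i+1}-q_i$. By Lemma~\ref{linear}(a), the reflection at $E$ therefore has derivative $H+O(\ve)$.

We will also use a \emph{source mirror}. It has the same curvature, is perpendicular to the first segment at distance $\ve$ from $P_0$, and faces away from $P_0$. By symmetry, the reflection in it also has derivative $H+O(\ve)$. Its outgoing normal rays form a graph $s=s(u)$ with slope $O(\ve)$ at $0$.

We now fix $\ve$ so small that these two derivatives are within $\ve_*/3$ of $H$, the slope is less than $1/3$, and no other segment passes through the base point of the source mirror.

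\subsection{Labels}
Next we choose the higher-order terms of the mirrors, so that a whole curve of rays hits every edge.

\begin{lem}[Fitting a mirror]\label{strip}
Let $P(x)$ be a smooth curve with $\dot P(0)\ne0$, and let $\mathbf n(x)$ be a smooth field of unit vectors with $\mathbf n\cdot\dot P=0$. Suppose a mirror at $P(0)$ has normal $\mathbf n(0)$ and satisfies $\dot{\mathbf n}(0)=\mathcal K\dot P(0)$. Then some mirror with the same $2$-jet contains $P(x)$ and has normal $\mathbf n(x)$ there, for all small $x$.
\end{lem}

\begin{proof}
Write the mirror as the graph of $h$ over its tangent space, and let $y(x)$ be the projection of $P(x)$. Let $\alpha(x)$ and $\beta(x)$ be the required corrections to the value and to the gradient of $h$ at $y(x)$. The hypotheses give $\beta=O(x^2)$ and $\dot\alpha=\beta\cdot\dot y$, so $\alpha=O(x^3)$. Choose a smooth function $\pi$ with $\pi(y(x))=x$, and add to $h$ the function
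\[
\eta\mapsto\alpha(\pi(\eta))+\beta(\pi(\eta))\cdot\big(\eta-y(\pi(\eta))\big).
\]
It is $O(|\eta|^3)$, and at $y(x)$ it has value $\alpha(x)$ and gradient $\beta(x)$.
\end{proof}

\begin{lem}[Label rays]\label{labels}
Without changing their $2$-jets, the mirrors can be chosen so that every segment carries a smooth curve of rays $R(x)$, defined for small $x$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $R(0)=0$ and $\dot R(0)=(0,\Lambda^{-i}e_1)$ on a segment of level $i\in[0,L)$.
\item The rays $R(x)$ of a stem pass through the edge of its junction. Those of the segment ending at $E$ hit the mirror at $E$ perpendicularly.
\item Each reflection from a segment to a following one sends $R(x)$ to $R(x')$. At $P_0$ we have $x'=x/\lambda$. At the last inner vertex of branch $1$ of module $j$ we have $x'=x/(1+2^{j-1}x)$. Everywhere else $x'=x$.
\end{enumerate}
\end{lem}

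\begin{proof}
Fix the faces at the junctions arbitrarily, with the given $2$-jets. The vector $e_1$ is tangent to the edges. By Lemma~\ref{linear}(c), each stem therefore carries a curve of rays through the edge that satisfies (a). Reflecting this curve in the two faces defines $R(x)$ on the other segments at the junction.

Along a link, propagate the curve by reflection until only two inner vertices remain. Call the resulting rays $R(x)$, and let $\tilde R(x)$ be the ray on the last segment to which (c) requires $R(x)$ to be sent. By Lemma~\ref{linear}(b), the two remaining mirrors send $R(x)$ to $\tilde R(x)+O(x^2)$. Let $v(x),\tilde v(x)$ be the directions of these rays and $r(x),\tilde r(x)$ smoothly chosen points on them. We look for reflection points $P=r+\alpha v$ and $\tilde P=\tilde r+\tilde\alpha\tilde v$ such that
\begin{equation}\label{ode}
(e-v)\cdot\dot P=0,\qquad(\tilde v-e)\cdot\dot{\tilde P}=0,\qquad\text{where }e=\frac{\tilde P-P}{|\tilde P-P|}.
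\end{equation}
The path turns at both vertices, so $(e-v)\cdot v$ and $(\tilde v-e)\cdot\tilde v$ do not vanish. Hence \eqref{ode} is a regular system of differential equations for $(\alpha,\tilde\alpha)$. Solve it with $P(0),\tilde P(0)$ at the two vertices.

The reflection points on the old mirrors satisfy \eqref{ode} at $x=0$, so they agree with $P,\tilde P$ to first order. Consequently the old normals agree to first order with the unit vectors along $e-v$ and $\tilde v-e$. Both $P$ and $\tilde P$ have non-zero velocity by Lemma~\ref{linear}(c). Lemma~\ref{strip} now gives two mirrors that send $R(x)$ exactly to $\tilde R(x)$.

On the segment ending at $E$, solve $v\cdot\dot P=0$ with $P(x)\in R(x)$ and $P(0)=E$, and put $\mathbf n=-v$. Lemma~\ref{linear}(c) gives $\dot{\mathbf n}(0)=(\Lambda-1)\dot P(0)$, so Lemma~\ref{strip} applies again.
\end{proof}

\subsection{The bodies}\label{bodies}
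Every mirror extends to an arbitrarily small body. Indeed, let $\phi$ be a defining function with positive definite Hessian on a small ball $B(P,2r)$ about its base point. Let $\psi\ge0$ be smooth and convex, with zero set $\bar B(P,r)$. For large $t$ the set $\{\phi+t\psi\le0\}$ is a body in $B(P,2r)$.

At a junction we first extend face $0$ to a body $O$. For face $1$ we then take $t$ to be a large regular value of $-\phi/\psi$ on $\partial O\setminus\bar B(P,r)$. The two boundaries are transversal outside $\bar B(P,r)$ by this choice, and inside it because $r$ is small. In this way we obtain a simple family. We make its bodies so small that each meets only the segments at its own vertex, and none contains the base point of the source mirror.

Finally we fix a small $x_0>0$, subject to conditions that appear in Section~\ref{sec:sites}. Let $z_*$ be the ray $R(x_0)$ of the first segment. Move the source mirror by a rigid motion of size $O(x_0)$ so that $z_*$ is its normal ray at the base point. The normal vector there is $\by_*$. Extend this mirror to a body $O_*$ so small that it is disjoint from the other bodies, from a fixed neighbourhood of the other segments, and from the rays $R(x)$, $0\le x\le x_0/\lambda$, of the first segment. The last requirement can be met because, by Lemmas~\ref{linear}(a) and \ref{labels}(a), distinct label rays cross the source mirror at distinct points.

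\section{Sites and perturbations}\label{sec:sites}

A \emph{path} is a finite directed path $\sigma$ in the graph that starts with the first segment. We write $|\sigma|$ for its number of segments, and we number its segments and its rounds from $0$. The \emph{trunk} is the infinite path that always takes branch $0$.

Following $z_*$ along a path gives a label ray $R(x)$ on each of its segments. By Lemma~\ref{labels}(c), in round $t$ the label is given by
\begin{equation}\label{digits}
\frac1x=\frac{\lambda^t}{x_0}+\sum_{l=0}^tD_l\lambda^{t-l}.
\end{equation}
Here $D_l\in[0,2^m)$ is the sum of $2^{j-1}$ over the modules $j$ whose branch $1$ has been used in round $l$. In particular, the label ray on segment number $i$ satisfies
\begin{equation}\label{decay}
|z|\le Cx_0\Lambda^{-i},\qquad\text{with $C$ independent of }x_0 .
\end{equation}
If $\sigma$ ends at a junction or at $E$, its \emph{site} $P_\sigma$ is the point where its last label ray hits the edge or the mirror.

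\begin{lem}[Separation]\label{sep}
If $x_0$ is small, there is $C$ such that the balls $B(P_\sigma,r_\sigma)$, with $r_\sigma=e^{-C|\sigma|}$, are pairwise disjoint.
\end{lem}

\begin{proof}
The sites at a given vertex lie on a regular curve parametrized by the label. So it suffices to show that two different paths ending at the same vertex, in rounds $t\le t'$, have labels with $|x-x'|\ge e^{-C(t+1)}$.

By \eqref{digits}, $\lambda^{-t}/x$ lies in an interval $[1/x_0,1/x_0+C']$, where $C'$ depends only on $m$. Take $x_0$ so small that $1/x_0+C'<\lambda/x_0$. Then $t<t'$ implies $|x-x'|\ge c\lambda^{-t}$.

If $t=t'$, then $1/x-1/x'$ is the value at $\lambda$ of a non-zero integer polynomial of degree at most $t$, with coefficients of modulus less than $2^m$. Since $\lambda$ has denominator $2^m$ in lowest terms, it is not a root. Thus $|1/x-1/x'|\ge2^{-mt}$, and $|x-x'|\ge c\,2^{-mt}\lambda^{-2t}$.
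\end{proof}

At some of the sites we will select one body through $P_\sigma$ and a vector $b_\sigma$, such that
\begin{equation}\label{flat}
|b_\sigma|\le e^{-k_\sigma|\sigma|/4},\qquad k_\sigma\ge k_0,\qquad k_\sigma\to\infty\text{ as }|\sigma|\to\infty .
\end{equation}
Let $\chi$ be a smooth function supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Replace each body $O$ by its image under
\[
q\mapsto q+\sum_\sigma\chi\Big(\frac{q-P_\sigma}{r_\sigma}\Big)b_\sigma,
\]
where the sum is over the sites at which $O$ was selected. The terms have disjoint supports, and their $C^r$ norms tend to zero for every $r$. So the map is $C^\infty$, and it is as $C^2$-close to the identity as we wish if $k_0$ is large. The new bodies therefore form a simple family $\cO$. In $B(P_\sigma,r_\sigma/4)$ the selected body coincides with the translate of the old one by $b_\sigma$. We say that its face has been \emph{translated at the site}.

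Let $\sigma$ be a path with segments $0,\dots,n$ that ends at $E$. Its \emph{excursion} consists of $\sigma$, the reflection at $E$, the reverse of $\sigma$, and the reflection in the source mirror. It defines local maps $F_0,\dots,F_{2n+1}$ on rays. Each $F_i$ is the reflection in the prescribed mirror, translated by $b_{\sigma'}$ if that mirror is translated at the corresponding site $P_{\sigma'}$. All other bodies are ignored. Orbits of these maps are called \emph{virtual trajectories}. For paths that do not end at $E$ we define the outward maps in the same way.

Let $\delta=e^{-kn}$ with $k\ge k_0$, and suppose that the mirrors used by the excursion are translated by at most $\sqrt\delta$. The \emph{tube} consists of the balls of radius $\delta^{2/3}$ about the label rays of $\sigma$ and about their reverses. By Lemma~\ref{linear}(b) and \eqref{decay}, if $x_0$ is small and then $k_0$ is large, we have in the tube
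\begin{equation}\label{deriv}
\begin{aligned}
\|DF_i-H\|&\le\ve_*&&\text{for }i=n,\ 2n+1,\\
\|DF_i-A\|&\le\ve_*\Lambda^{-\min\{i,2n-i\}}&&\text{otherwise.}
\end{aligned}
\end{equation}
Hence Lemma~\ref{cones} applies to the difference of any two virtual trajectories in the tube, with $\Gamma$ bounded independently of $n$. We also require that the normal rays of the source mirror near $z_*$ form a graph $s=s(u)$ of slope at most $1$. This completes the conditions on $x_0$.

\begin{lem}\label{real}
If $k_0$ is large, a virtual trajectory in the tube is a billiard trajectory of $\cO$ provided that $(2a-1)\Delta>0$ at each junction. Here $a$ is the prescribed face, and $\Delta$ is evaluated on the ray of the stem, for the translated faces.
\end{lem}

\begin{proof}
At each site, all the points involved lie in $B(P_\sigma,r_\sigma/4)$, so the reflection points lie on the actual bodies. It remains to see that no flight is interrupted.

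A flight meets the body on which it reflects only at the reflection point, by convexity. It avoids the bodies at other vertices because these are small. It meets $O_*$ only at the two ends of the excursion, because on the first segment all labels after round $0$ lie in $(0,x_0/\lambda]$.

At a junction, let $P'$ be the point where the ray of the stem meets face $1-a$. The body of that face lies behind its tangent hyperplane at $P'$. By the sign of $\Delta$ and \eqref{acute}, the reflection point is strictly in front of this hyperplane. By \eqref{acute} again, so are the two flights that end at it.
\end{proof}

\section{Traps}\label{sec:traps}

We choose the translations in stages $k=k_0,k_0+1,\dots$. Stage $k$ concerns only sites in the rounds $N_{k-1},\dots,N_k-1$, where $N_{k_0-1}=0$. We maintain the following property.
\begin{equation}\label{trunk}
\parbox{0.82\textwidth}{No face used by the trunk is translated at a site of the trunk. At its sites in rounds below $N_k$, the label ray satisfies $\Delta<0$.}
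\end{equation}

\begin{rem}[Constants]
Below, $\gamma\in(0,1)$ is a small constant that is fixed in the proof of Theorem~\ref{traps}. Until then, $c,C>0$ and implied constants do not depend on $\gamma$. They never depend on $k$, on $N_k$ or on the path. We take $k_0$ large, and then $N=N_k$ large in terms of $\gamma$ and of the previous stages.
\end{rem}

\subsection{Words}
All paths that reach $E$ in round $N-1$ have segments $0,\dots,n$ for the same $n=n_k$, and $(N-1)L\le n\le NL$. Put $\delta=e^{-kn}$ and define the integer $K$ by
\begin{equation}\label{K}
\tfrac12\gamma\Lambda^{2n}<2^K\le\gamma\Lambda^{2n}.
\end{equation}
Since $\lambda^2<2$, we have $N-K\ge cN>N_{k-1}$. Round $N-K$ starts with segment number
\[
i_0=(N-K)L\ge cn .
\]

A \emph{word} is an array $w=(w_{h,j})$ of zeros and ones, with $1\le h\le K$ and $1\le j\le m$. Its path $\sigma_w$ follows the trunk during the first $N-K$ rounds, and takes branch $w_{h,j}$ of module $j$ in round $N-h$. At the exit it takes branch $0$, except in round $N-1$, where it goes to $E$ if $w\ne0$. Thus $\sigma_0$ is an initial piece of the trunk.

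Propagate the normal rays of the source mirror along the trunk up to segment $i_0$. Let $\Lambda^{i_0}\xi$ be the difference between the $u$-coordinate of the image and that of the label ray. Normal rays within $O(\delta)$ of $z_*$ stay in the tube. By Lemma~\ref{cones}(a), on these rays $\xi$ is a continuous function of the initial $u$-coordinate that multiplies distances by at least $c$. By invariance of domain, every $\xi=O(\delta)$ is attained by a normal ray $z(\xi)$, with $z(0)=z_*$ and $|z(\xi)-z_*|\le C|\xi|$.

Let $\eta_1,\dots,\eta_m$ be the basis dual to $\ell_1,\dots,\ell_m$. Define $\rho_h>0$ by
\[
\rho_1+\dots+\rho_h=\delta\,2^{h-K}\frac h{h+1},
\]
so that
\begin{equation}\label{gap}
\rho_h-(\rho_1+\dots+\rho_{h-1})=\frac{\delta\,2^{h-K}}{h(h+1)} .
\end{equation}
For any array $w$ with entries in $[0,1]$ put
\[
\xi(w)=\sum_{h,j}w_{h,j}\,\rho_h\,\eta_j,\qquad z_w=z(\xi(w)).
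\]
Then $|z_w-z_*|\le C\delta$. Our aim is to make the ray $z_w$ follow the path $\sigma_w$, for every word $w$.

\subsection{The translations}
We go through the sites of the paths $\sigma_w$ in the rounds $N_{k-1},\dots,N-1$, in order of increasing length. They are of three kinds.

\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \emph{Cutting sites.} These are the sites at the splitter of module $j$ in round $N-h$, where $1\le h\le K$. Such a site determines the entries of $w$ that have been used before it. Let $\bar w$ be the array with those entries and with all other entries, including $\bar w_{h,j}$, equal to $1/2$. Propagate $z_{\bar w}$ virtually up to the stem. Translate face $1$ along this ray so that the ray hits the edge, that is, so that $\Delta=0$ on it.

\item \emph{Other sites at junctions.} All the paths $\sigma_w$ through such a site use the same face there. (At a merger, recall that the site determines the incoming branch.) Translate the other face by $-\sqrt\delta\,d_*$.

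\item \emph{Sites at $E$.} Such a site determines a word $w\ne0$. Propagate $z_w$ virtually along $\sigma_w$. The Gauss map of the mirror at $E$ is a local diffeomorphism, so the mirror has a point near the site where the normal is opposite to this ray. Translate that point to the nearest point of the ray.
\end{enumerate}

In (1) and (3), Lemma~\ref{labels}(b) shows that the translation is at most $C$ times the distance from the ray used to the label ray. In (2) the face that is used does not move. By induction on $i$, all the rays considered are within $C^{i+1}\delta$ of the label ray on segment $i$. For $k_0$ large this is much smaller than $\delta^{2/3}$. So these rays stay in the tube, all translations have length at most $\sqrt\delta$, and \eqref{flat} holds with $k_\sigma=k$.

At a site of the second kind, $|\Delta|\le C\delta^{2/3}$ in the tube before the translation, and the translation delays the unwanted face by at least $\sqrt\delta/2$. Hence the condition of Lemma~\ref{real} holds there in the whole tube. By \eqref{trunk} for the previous stage and continuity, the same is true at the finitely many sites of the trunk in rounds below $N_{k-1}$, if $N$ is large. Only the cutting sites require an estimate.

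\begin{lem}[Distance from the cuts]\label{margin}
Let $w$ be a word. Consider its cutting site $(h,j)$, and let $i$ be the number of the stem in $\sigma_w$. There the virtual trajectory of $z_w$ satisfies
\[
(2w_{h,j}-1)\Delta\ge c\,\gamma^{-1}\delta\Lambda^{-i}.
\]
\end{lem}

\begin{proof}
Let $\xi=\xi(w)-\xi(\bar w)$. Then $\ell_j(\xi)=\sum_{h'\le h}(w_{h',j}-\frac12)\rho_{h'}$, so \eqref{gap} gives
\begin{equation}\label{xi}
(2w_{h,j}-1)\ell_j(\xi)\ge\frac{\delta\,2^{h-K}}{2h(h+1)},\qquad|\xi|\le C\delta\,2^{h-K}.
\end{equation}
For $l\le i$ let $\zeta_l=(u_l,s_l)$ be the difference of the virtual trajectories of $z_w$ and $z_{\bar w}$ on segment $l$. We have $|s_0|\le|u_0|$ and $u_{i_0}=\Lambda^{i_0}\xi$. By Lemma~\ref{cones}(a) and \eqref{deriv},
\[
|u_{l+1}-\Lambda u_l|\le\Lambda^{-l}|u_l|,\qquad
\frac{|s_{l+1}|}{|u_{l+1}|}\le\Lambda^{-1}\frac{|s_l|}{|u_l|}+\Lambda^{-l}.
\]
Iterate the first inequality from $i_0$ and the second from $0$. Since $i\ge i_0\ge cn$, we get
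\[
\Lambda^{-i}\zeta_i=(\xi,0)+O(e^{-cn}|\xi|).
\]
By \eqref{decay}, in the tube on segment $i$ the differential of $\Delta$ is within $O(e^{-cn})$ of its unperturbed value at $z=0$. Also, $\Delta$ vanishes on the trajectory of $z_{\bar w}$. Hence on that of $z_w$,
\[
\Lambda^{-i}\Delta=\ell_j(\xi)+O(e^{-cn}|\xi|).
\]
Since $h\le n$, \eqref{xi} shows that the error is less than half the main term when $N$ is large. Finally $i\ge(N-h)L\ge n-hL$, so
\[
(2w_{h,j}-1)\Delta\ge c\,\Lambda^i\,\frac{\delta\,2^{h-K}}{h^2}
\ge c\,\delta\Lambda^{-i}\cdot\frac{\Lambda^{2n}}{2^K}\cdot\frac{(2/\lambda^2)^h}{h^2}.
\]
The middle factor is at least $\gamma^{-1}$ by \eqref{K}, and the last one is bounded below by \eqref{lambda}.
\end{proof}

For $w=0$ the trajectory of $z_w=z_*$ consists of the label rays of the trunk. So Lemma~\ref{margin} and the remarks preceding it show that \eqref{trunk} holds after stage $k$. This completes the inductive construction of $\cO$. By Lemma~\ref{sep}, later stages do not change the bodies in the balls about the sites of stage $k$.

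\subsection{Repeated excursions}
For $w\ne0$, the virtual trajectory of $z_w$ is perpendicular to the mirrors at both ends of $\sigma_w$. It is therefore periodic, with period $p=2n+2$. We now concatenate these $2^{mK}-1$ periodic trajectories.

\begin{proof}[Proof of Theorem~\ref{traps}]
Let $\mathbf w=(w^1,\dots,w^J)$ be a sequence of non-zero words. Let $F_i$ and $\bar z_i$, $0\le i<Jp$, be the maps and the rays of the corresponding periodic trajectories, written one after another, and put $\bar z_{Jp}=z_*$. Let $B_i\in\{A,H\}$ be as in \eqref{deriv}. The maps
\[
g_i(\zeta)=F_i(\bar z_i+\zeta)-\bar z_{i+1}-B_i\zeta
\]
are $\ve_*$-Lipschitz while $\bar z_i+\zeta$ is in the tube, and $|g_i(0)|\le C\delta$. Choose $R=C_1\delta$, with $C_1$ a constant so large that Lemma~\ref{shadow} applies and $|z_w-z_*|+\delta\le R/4$ for all $w$. Let $\cA(\mathbf w)$ be the compact set of rays $z_0$ whose virtual trajectory $z_i$ satisfies $|z_i-\bar z_i|\le R$ for $0\le i\le Jp$. These trajectories stay in the tube.

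\emph{They are billiard trajectories.} Apply Lemma~\ref{cones}(b) to a single excursion. On segment $i\le n$ and on its reverse, the trajectory is within $C\delta\Lambda^{-i}$ of the periodic one. So at a cutting site the two values of $\Delta$ differ by at most $C\delta\Lambda^{-i}$, both on the way out and on the way back. We now fix $\gamma$ so small that this is less than the bound of Lemma~\ref{margin}. Then Lemma~\ref{real} applies. Different sequences $\mathbf w$ prescribe different sequences of faces, so the sets $\cA(\mathbf w)$ are pairwise disjoint.

\emph{Their measure.} By \eqref{deriv}, the map $z_0\mapsto z_{Jp}$ is Lipschitz on $\cA(\mathbf w)$ with constant $(C\Lambda^{2n})^J$. Fix the $s$-coordinate of $z_0$ within $\delta$ of that of $z_*$. By Lemma~\ref{shadow}, as $z_0$ ranges over this slice of $\cA(\mathbf w)$, the $u$-coordinate of $z_{Jp}$ covers a ball of radius $\delta$. So the slice has $m$-dimensional volume at least $c\,\delta^m(C\Lambda^{2n})^{-mJ}$. Integrate over $s$ and sum over $\mathbf w$. By \eqref{K}, the union $\cA_{k,J}$ of the sets $\cA(\mathbf w)$ has volume at least
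\[
c\,\delta^{2m}\left(\frac{2^{mK}-1}{(C\Lambda^{2n})^m}\right)^{J}\ge c\,\delta^{2m}(c\gamma^m)^J .
\]
Near $\by_*$ the ray $z$ is a smooth coordinate on $M$, in which $\mu$ has a smooth positive density. This gives $\mu(\cA_{k,J})\ge c_0^J\mu(\cB_k)$, with $c_0$ independent of $k$ and $J$.

\emph{The remaining claims.} The reflections numbered $i<i_0$ occur within $C\delta^{2/3}$ of those of the label rays of the trunk. By \eqref{decay}, those numbered $i_0\le i\le n$ occur within $C\Lambda^{-i}$ of the vertices of the graph, whose segments all have length one. The same holds on the way back. So, up to an error $Cn\delta^{2/3}+C\Lambda^{-i_0}\le e^{-cn}$, all excursions have the same length $t_k$, which is comparable to $n$. Finally, reflection number $i_0$ takes place at a cutting site, where a ray of the tube hits the edge. It is therefore within $C\delta^{2/3}\le\sqrt\delta$ of the edge.
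\end{proof}

\section{Correlations}\label{sec:corr}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{traps} with $n_k\ge k^2$ so large that $\omega(t)\ge k$ for all $t\ge n_k$. Rescaling $\cO$ changes only the constants. The excursions stay in the convex hull of $\cO$, so they are trajectories in $Q$.

Let $J_k=\lfloor kn_k/|\log c_0|\rfloor$, so that $c_0^{J_k}\ge\delta_k$. Both $J_kp_k$ and $J_kt_k$ are comparable to $kn_k^2$. If $\theta_k$ denotes either of them, then $\omega(\theta_k)\sqrt{\theta_k}\ge ck^{3/2}n_k$ for large $k$. Hence
\begin{equation}\label{beats}
e^{\omega(\theta_k)\sqrt{\theta_k}}\,\delta_k^{\,r}\to\infty\qquad\text{for every }r>0 .
\end{equation}

Near $\by_*$ in $\bT^d\times S^{d-1}$ use coordinates $(z,\tau)$, where $z$ is the ray and $\tau$ is the signed distance along it from the source mirror. Fix a small $\tau_*>0$ and a large $C$. Choose smooth functions $0\le f_k\le1$, equal to $1$ on the box
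\[
\{|z-z_*|\le C\delta_k,\ |\tau|\le\tau_*\},
\]
supported in the box of twice that size, and with $\|f_k\|_{C^r}\le C_r\delta_k^{-r}$. The integrals of $f_k$ with respect to $\mu$ and $\nu$ are $O(\delta_k^{2m})$. So, for large $k$,
\begin{equation}\label{lower}
\cC_{J_kp_k}(f_k)\ge\mu(\cA_{k,J_k})-C\delta_k^{4m}\ge c\,\delta_k^{2m+1}.
\end{equation}
For the flow, consider the points with $z\in\cA_{k,J_k}$ and $\tau_*/3<\tau<2\tau_*/3$. Since $J_ke^{-cn_k}\to0$, at time $J_kt_k$ they are again in the box where $f_k=1$. Hence also $\hat\cC_{J_kt_k}(f_k)\ge c\,\delta_k^{2m+1}$.

Let $\mathsf q_k(f)$ be $e^{\omega(\theta_k)\sqrt{\theta_k}}$ times the correlation of $f$ at time $\theta_k$, for the map or for the flow. These are continuous quadratic forms on $C^\infty$. By \eqref{beats} and the lower bounds just proved,
\begin{equation}\label{blow}
\mathsf q_k(f_k)/\|f_k\|_{C^r}^2\to\infty\qquad\text{for every }r .
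\end{equation}
Suppose that one of the closed sets $\{f:\sup_k|\mathsf q_k(f)|\le l\}$, $l=1,2,\dots$, has an interior point $f$. The identity
\[
2\mathsf q_k(g)=\mathsf q_k(f+g)+\mathsf q_k(f-g)-2\mathsf q_k(f)
\]
then bounds the $\mathsf q_k$ uniformly on a $C^r$-ball about $0$, for some $r$. This contradicts \eqref{blow}. So all these sets are nowhere dense, and $\sup_k|\mathsf q_k(f)|=\infty$ on a residual set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tools}]
(a) Suppose $T^l$ has ergodic components $M_1,\dots,M_r$ of positive measure that cover $M$ up to a null set. Repeat the last proof with $J_k$ rounded down to a multiple of $l$, and with $(\int f\,d\mu)^2$ replaced by
\[
\sum_i\mu(M_i)^{-1}\Big(\int_{M_i}f\,d\mu\Big)^2 .
\]
For $f=f_k$ this is still $O(\delta_k^{4m})$, so \eqref{lower} persists. Hence for some $f\in C^\infty$ the correlations on some $M_i$ do not decay exponentially. A Young tower with exponential tails would give exponential mixing up to a finite period \cite{You}.

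(b) For each $k$, the probability in question is at least $c_0^{\lceil n/p_k\rceil}\mu(\cB_k)$. Let $n\to\infty$ and then $k\to\infty$.

(c) Take $\cB=\cB_k$, $\ve=\sqrt{\delta_k}$ and $J=n_k$. Let $n$ be the time of the collision near an edge in the last excursion. Then $n\ge(n_k-1)p_k$, which exceeds $C|\log\delta_k|=Ckn_k$ for large $k$, because $n_k\ge k^2$. The proposed bound would give $c_0^{n_k}\le Ce^{-qkn_k/2}$, which is false for large $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDL} V.~Baladi, M.~F. Demers, and C.~Liverani. Exponential decay of correlations for finite horizon Sinai billiard flows. \emph{Invent. Math.}, 211:39--177, 2018.

\bibitem{BCST02} P.~B\'alint, N.~Chernov, D.~Sz\'asz, and I.~P. T\'oth. Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem. \emph{Ann. Henri Poincar\'e}, 3:451--482, 2002.

\bibitem{BCST03} P.~B\'alint, N.~Chernov, D.~Sz\'asz, and I.~P. T\'oth. Geometry of multi-dimensional dispersing billiards. \emph{Ast\'erisque}, 286:119--150, 2003.

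\bibitem{BT08} P.~B\'alint and I.~P. T\'oth. Exponential decay of correlations in multi-dimensional dispersing billiards. \emph{Ann. Henri Poincar\'e}, 9:1309--1369, 2008.

\bibitem{BT12} P.~B\'alint and I.~P. T\'oth. Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard. \emph{Nonlinearity}, 25:1275--1297, 2012.

\bibitem{BoT} K.~B\"or\"oczky, Jr. and G.~Tardos. The longest segment in the complement of a packing. \emph{Mathematika}, 49, 2002.

\bibitem{Buz} J.~Buzzi. No or infinitely many a.c.i.p. for piecewise expanding $C^r$ maps in higher dimensions. \emph{Comm. Math. Phys.}, 222:495--501, 2001.

\bibitem{CCL} G.~Canestrari, S.~Chen, and C.~Liverani. Sinai billiards and the Lorentz gas in dimension three. arXiv:2612.34990, 2026.

\bibitem{Che} N.~Chernov. Decay of correlations and dispersing billiards. \emph{J. Stat. Phys.}, 94:513--556, 1999.

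\bibitem{CM} N.~Chernov and R.~Markarian. Dispersing billiards with cusps: slow decay of correlations. \emph{Comm. Math. Phys.}, 270:727--758, 2007.

\bibitem{CZ} N.~Chernov and H.-K. Zhang. A family of chaotic billiards with variable mixing rates. \emph{Stoch. Dyn.}, 5:535--553, 2005.

\bibitem{DT} J.~De~Simoi and I.~P. T\'oth. An expansion estimate for dispersing planar billiards with corner points. \emph{Ann. Henri Poincar\'e}, 15:1223--1243, 2014.

\bibitem{Esl} P.~Eslami. On piecewise expanding maps. arXiv:1711.09245, 2017.

\bibitem{Esl26} P.~Eslami. An explicit three-dimensional dispersing billiard with finite horizon. arXiv:2611.25175, 2026.

\bibitem{HZ} M.~Henk and C.~Zong. Segments in ball packings. \emph{Mathematika}, 47, 2000.

\bibitem{NT} P.~N\'andori and I.~P. T\'oth. Explicit examples of dispersing billiards on the torus with finite horizon and no corner points. arXiv:2612.15017, 2026.

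\bibitem{PTT} A.~Plakhov, S.~Tabachnikov, and D.~Treschev. Billiard transformations of parallel flows: a periscope theorem. arXiv:1602.07961, 2016.

\bibitem{Sz} D.~Sz\'asz. Multidimensional hyperbolic billiards. arXiv:1701.02955, 2017.

\bibitem{Tsu} M.~Tsujii. Piecewise expanding maps on the plane with singular ergodic properties. \emph{Ergodic Theory Dynam. Systems}, 20:1851--1857, 2000.

\bibitem{You} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.}, 147:585--650, 1998.

\end{thebibliography}

\end{document}
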